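\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{problem}{Problem}

\let\Re=\undefined
\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[A local criterion for the a.c. spectrum]{A local criterion for the absolutely continuous spectrum of Jacobi matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the essential support of the absolutely continuous spectrum of a Jacobi matrix, with no decay or regularity assumed. Up to a null set, it is the set of convergence of one series, whose $j$-th term is given by a determinantal formula in the coefficients with indices of order $2^j$. It is also the set where the Christoffel--Darboux kernel tends to the sine kernel with errors square summable over dyadic scales.
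\end{abstract}
\maketitle

Our object is the Jacobi matrix
\begin{equation}\label{jacobi}
J=\left[\begin{array}{cccc}
v_1&a_1&0&\ldots\\
a_1&v_2&a_2&\ldots\\
0&a_2&v_3&\ldots\\
\ldots&\ldots&\ldots&\ldots
\end{array}\right],\qquad a_n>0,\quad v_n\in\mathbb R,\quad \sup_n\,(a_n+a_n^{-1}+|v_n|)<\infty,
\end{equation}
together with the equation
\begin{equation}\label{eq}
a_{n-1}u_{n-1}+v_nu_n+a_nu_{n+1}=zu_n,\qquad n\ge1,\quad a_0=1.
\end{equation}
Let $\rho$ be the spectral measure of $J$ for the first basis vector. The set $\Sigma_{ac}(J)=\{x:\rho'(x)>0\}$ is the essential support of the absolutely continuous (a.c.) spectrum. All relations between sets of energies are understood up to Lebesgue measure zero.

Denisov \cite{d}, answering a question of Last \cite{last}, proved that $\Sigma_{ac}(J)=[-2,2]$ if $a_n=1$, $v_n\to0$, and $v_{n+q}-v_n\in\ell^2$ for some $q$. This is one of a family of theorems \cite{DK,ks,ksh,lu,ll} which say that a locally defined irregularity of the coefficients does no harm when it is square summable. Each has its own notion of irregularity, and none of these conditions is necessary for a.c. spectrum. The question behind them is the following.

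\begin{problem}
Is there a quantity, computed from finite pieces of an arbitrary $J$, whose square summability describes $\Sigma_{ac}(J)$ exactly?
\end{problem}

We show that there is. For finite intervals of positive integers $A,B$, each with at least two points, and for real $x$, put
\[
d(A,B;x)=\max_u\,\ln\frac{\|u\|_{\ell^2(B)}}{\|u\|_{\ell^2(A)}}-\min_u\,\ln\frac{\|u\|_{\ell^2(B)}}{\|u\|_{\ell^2(A)}},
\]
where $u$ runs over all nonzero real solutions of \eqref{eq} with $z=x$. Fix any $\theta>1$, for instance $\theta=2$, and let
\[
W_s=\{n: s/\theta<n\le s\},\qquad \Delta_j(x)=\max_{\theta^j\le s\le\theta^{j+1}}d(W_{\theta^j},W_s;x),\quad j\ge j_0.
\]
Here $j_0$ is so large that all these windows contain at least two points. No boundary condition is imposed on $u$, so $\Delta_j$ depends only on the block of $J$ with indices in $(\theta^{j-1},\theta^{j+1}]$. Our main result, Theorem \ref{main}, is that for every matrix \eqref{jacobi}
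\begin{equation}\label{answer}
\Sigma_{ac}(J)=\Bigl\{x\in\mathbb R:\ \sum_j\Delta_j(x)^2<\infty\Bigr\}.
\end{equation}

There are three sections. The first gives a determinantal formula for $d$ and proves that the series converges on $\Sigma_{ac}(J)$. The second proves the converse. In the third we characterize $\Sigma_{ac}(J)$ by the rate in bulk universality, and we derive from \eqref{answer} a cut-and-paste principle and a Pearson-type theorem on an arbitrary background. Two lemmas on subharmonic functions are placed in the Appendix.

The classical exact descriptions of $\Sigma_{ac}(J)$, by subordinacy \cite{gp,kp} and by averages of transfer matrices \cite{ls}, follow solutions from the origin to infinity. If $\sum\Delta_j(x)<\infty$, then no solution is subordinate, so the content of \eqref{answer} is the exponent $2$ and the necessity. Remling's theorem \cite{rem} gives a local necessary condition for general $J$, but it says nothing about a decaying potential at energies in $(-2,2)$. The closest predecessor of \eqref{answer} is the Szeg\H{o} theorem of Bessonov and Denisov \cite{bd}. It characterizes canonical systems with finite logarithmic integral through determinants of the Hamiltonian averaged over intervals of fixed length. We use a similar quantity on geometrically growing intervals, at each energy separately, and no logarithmic integral has to converge. We take the canonical system attached to an energy from Eichinger, Luki\'c, and Simanek \cite{els}, who proved the convergence of the normalized Gram matrices of solutions, and bulk universality, almost everywhere on $\Sigma_{ac}(J)$.

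Notation: $m(z)=\int(t-z)^{-1}d\rho(t)$. It has finite nontangential limits almost everywhere, and $\Sigma_{ac}(J)$ is the set where the limit lies in the upper half-plane $\mathbb C^+$. For a $2\times2$ matrix $M$, we write $M\cdot w$ for the M\"obius action and $M^\circ=M-\frac12(\tr M)I$. For real positive definite $M,M'$, let
\[
\tau(M)=\sqrt{\det M},\qquad d(M,M')=\tfrac12\ln(\lambda_+/\lambda_-),
\]
where $\lambda_+\ge\lambda_-$ are the eigenvalues of $M^{-1}M'$. This is the hyperbolic distance between the point $(-M_{12}+i\tau(M))/M_{11}$ and the corresponding point for $M'$. Both $\tau$ and $d$ are invariant under $M\mapsto U^tMU$, $U\in SL_2(\mathbb R)$, and
\begin{equation}\label{hyp}
\tr M=2\tau(M)\cosh d(M,I),\qquad \|M^\circ\|=\tau(M)\sinh d(M,I).
\end{equation}
Positive constants $C,c$ may depend on $J$, $\theta$, and the energy or set of energies under discussion, but never on the scale.

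\section{Determinantal formula and necessity.}

Let $P(z),Q(z)$ solve \eqref{eq} with $P_0=0$, $P_1=1$, $Q_0=-1$, $Q_1=0$. The polynomials $P_n$, $n\ge1$, are orthonormal with respect to $\rho$, and $K_N(z,w)=\sum_{n\le N}P_n(z)P_n(w)$ is the Christoffel--Darboux kernel. The Weyl solution satisfies
\begin{equation}\label{weyl}
\Im z\sum_{n\ge1}|m(z)P_n(z)+Q_n(z)|^2=\Im m(z),\qquad z\in\mathbb C^+.
\end{equation}
Put $\xi_n=(P_n,Q_n)^t$. The matrix $T_n(z)$ with rows $\xi_n^t$ and $a_n\xi_{n+1}^t$ has determinant $1$. Let $D_{n,k}=\det(\xi_n,\xi_k)$. As a function of $k$, this is the solution with $D_{n,n}=0$ and $D_{n,n+1}=1/a_n$. Therefore
\[
D_{n,k}(z)=-D_{k,n}(z)=\frac{\det(z-J_{(n,k)})}{a_n\cdots a_{k-1}},\qquad n<k,
\]
where $J_{(n,k)}$ is the block with indices strictly between $n$ and $k$, and the empty determinant is $1$. The zeros are real, so
\begin{equation}\label{mono}
|D_{n,k}(x+iy)|\ge|D_{n,k}(x)|.
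\end{equation}
For intervals with at least two points, define
\[
S(A,B;z)=\sum_{n\in A,\,k\in B}|D_{n,k}(z)|^2,\qquad G_A=\sum_{n\in A}\xi_n(x)\xi_n(x)^t,\qquad \tau_A=\tau(G_A).
\]

\begin{lemma}\label{alg}
For real $x$, we have $d(A,B;x)=d(G_A,G_B)$ and
\begin{equation}\label{det}
S(A,B;x)=2\tau_A\tau_B\cosh d(A,B;x).
\end{equation}
In particular,
\[
\cosh d(A,B;x)=\frac{S(A,B;x)}{\sqrt{S(A,A;x)\,S(B,B;x)}}.
\]
Moreover, with $c$ independent of $x$,
\begin{equation}\label{super}
\tau(G_A+G_B)^2=\tau_A^2+\tau_B^2+2\tau_A\tau_B\cosh d(A,B;x),\qquad \tau_A\ge c|A|.
\end{equation}
\end{lemma}
\begin{proof}
If $u_n=\xi_n^t\gamma$, then $\|u\|^2_{\ell^2(A)}=\gamma^tG_A\gamma$, which gives the first claim. The eigenvalues of $G_A^{-1}G_B$ are $e^{\pm d}\tau_B/\tau_A$, and expanding the squares shows that $S(A,B;x)=\det G_A\cdot\tr(G_A^{-1}G_B)$. This proves \eqref{det} and the identity in \eqref{super}. Hence $\tau$ is superadditive. The lower bound follows because $\tau_{\{n,n+1\}}=1/a_n$.
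\end{proof}

For real $x$, let $H(s)=\xi_n(x)\xi_n(x)^t$ when $n-1<s\le n$, and let $G(s)=G(s;x)=\int_0^sH$. Define $Y(s)=Y(s,z;x)$ by
\[
Y'=(z-x)\Omega HY,\qquad Y(0)=I,\qquad \Omega=\left[\begin{array}{cc}0&-1\\1&0\end{array}\right].
\]
If $U\in SL_2(\mathbb R)$, then $U^{-1}\Omega=\Omega U^t$. So $U^{-1}YU$ solves the same problem with $U^tHU$ in place of $H$.

\begin{lemma}\label{can}
We have $Y(n,z;x)=T_n(x)^{-1}T_n(z)$. Let $\gamma\in\mathbb C^2$, $u_n=\xi_n(z)^t\gamma$, and $f=Y\gamma$. Then $\xi_n(x)^tf(s)=u_n$ for $n-1\le s\le n$. The flux $F_n(u)=a_n\Im(u_{n+1}\overline{u_n})$ satisfies
\begin{equation}\label{flux}
F_n(u)=-\Im\bigl(f_1(n)\overline{f_2(n)}\bigr),\qquad F_n(u)-F_{n-1}(u)=\Im z\,|u_n|^2.
\end{equation}
\end{lemma}
\begin{proof}
Write $\xi_n=\xi_n(x)$ and $\gamma_n=T_n(x)^{-1}T_n(z)\gamma$. Then $\gamma_0=\gamma$, $\xi_n^t\gamma_n=u_n$, and $\xi_{n+1}^t\gamma_n=u_{n+1}$. By \eqref{eq},
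\[
\xi_n^t(\gamma_n-\gamma_{n-1})=0,\qquad a_n\xi_{n+1}^t(\gamma_n-\gamma_{n-1})=(z-x)u_n.
\]
Thus $\gamma_n-\gamma_{n-1}=(z-x)u_n\Omega\xi_n$. The linear interpolation of $\gamma_n$ therefore solves the differential equation and equals $f$. The first formula in \eqref{flux} holds because $T_n(x)\in SL_2(\mathbb R)$. For the second, multiply \eqref{eq} by $\overline{u_n}$ and take the imaginary part.
\end{proof}

The next auxiliary bound matches the length $N$ with the energy scale $1/N$.

\begin{lemma}\label{linear}
For almost every $x\in\Sigma_{ac}(J)$, we have $\tr G(N;x)=O(N)$.
\end{lemma}
\begin{proof}
Let $E_0$ be a set on which $\rho'\ge c$. Let $E\subset E_0$ be a compact set of positive measure such that $|E_0\cap(t-r,t+r)|\ge r$ for all $t\in E$ and $r\le r_0$. Take $g$ and $E_\Lambda$ from Lemma \ref{maxp} of the Appendix. Countably many sets $E_\Lambda$ of this kind cover almost all of $\Sigma_{ac}(J)$.

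Fix $x\in E_\Lambda$ and $N\ge1/r_0$. Let $R$ be the polynomial $K_N(\cdot,x)$, with any zeros in $\mathbb C^+$ replaced by their conjugates. This does not change its modulus on $\mathbb R$. The function $\Psi=\ln|R|-Ng$ attains its maximum $M$ over $\mathbb C$ at some $t\in E$, and $M\ge\ln|R(x)|$. Since $|R(t+i/N)|\ge|R(t)|$, we have $M-\Psi(t+i/N)\le\pi\Lambda$.

The function $M-\Psi$ is nonnegative and harmonic in $\mathbb C^+$, so it majorizes the Poisson integral of its boundary values. Consequently
\[
\int_{|s-t|<1/N}(M-\Psi(s))\,ds\le2\pi^2\Lambda/N.
\]
By Chebyshev's inequality, $\ln|R|\ge\Psi\ge M-4\pi^2\Lambda$ on a subset of $E_0$ of measure at least $1/(2N)$. Hence
\[
K_N(x,x)=\int|R|^2d\rho\ge cN^{-1}K_N(x,x)^2,
\]
which is the required bound for $G_{11}$. The polynomials $a_1Q_{n+1}$, $n\ge1$, are orthonormal for the matrix obtained by deleting the first row and column of $J$. That matrix has the same $\Sigma_{ac}$, so the same argument bounds $G_{22}$.
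\end{proof}

We now prove the necessity in \eqref{answer}, uniformly in the choice of windows.

\begin{theorem}\label{nec}
For almost every $x\in\Sigma_{ac}(J)$ there are $U_j\in SL_2(\mathbb R)$ and $\eta\in\ell^2$ such that
\begin{equation}\label{frame}
\|(U_j^tG(s)U_j)^\circ\|\le\eta_j2^j,\qquad 0\le s\le2^j.
\end{equation}
For such $x$ and every $\epsilon>0$,
\begin{equation}\label{uniform}
d(A,B;x)\le C\eta_j/\epsilon\quad\text{whenever}\quad A,B\subset[1,2^j],\quad |A|,|B|\ge\max(2,\epsilon2^j).
\end{equation}
\end{theorem}
\begin{proof}
The matrix $G_A$ is a difference of two values of $G$. So \eqref{uniform} follows from \eqref{frame}, \eqref{hyp}, \eqref{super}, and the triangle inequality. By linear interpolation, it is enough to prove \eqref{frame} for integers $s=N\le2^j$.

By Lemma \ref{linear}, we may work on a compact set $E$ with two properties. First, $\tr G(N;t)\le C_0N$ for all $N$ and all $t\in E$. Second, $m(z)$ belongs to a fixed compact set $\mathcal K\subset\mathbb C^+$ whenever $\dist(\Re z,E)\le\Im z$ and $0<\Im z\le1$.

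Let $h=h_j=\beta2^{-j}$. If $t\in E$ and $|z-t|\le3h$, then $\|Y(N,z;t)-I\|\le e^{3\beta C_0}-1$. Fix $\beta\in(0,1)$ so small that all these matrices map $\mathcal K$ into one compact subset of $\mathbb C^+$, with Lipschitz constant at most $2$. For $x\in E$,
\[
Y(N,z;x)=Y(N,t;x)\,Y(N,z;t).
\]
The first factor on the right may be large, but it is real and so acts as a hyperbolic isometry. We conclude that if $\dist(z,E)\le3h$ and $w,w'\in\mathcal K$, then $Y(N,z;x)\cdot w$ and $Y(N,z;x)\cdot w'$ lie in $\mathbb C^+$, and
\begin{equation}\label{lip}
\dist_{\rm hyp}\bigl(Y(N,z;x)\cdot w,\ Y(N,z;x)\cdot w'\bigr)\le C|w-w'|.
\end{equation}

Fix $x\in E$. Put $\zeta=m(x+ih)$, $\varphi(w)=(w-\zeta)/(w-\bar\zeta)$, and
\[
f_+(z)=\varphi\bigl(Y(N,z;x)\cdot m(z)\bigr),\qquad f_-(z)=\varphi\bigl(Y(N,z;x)\cdot\zeta\bigr).
\]
Let $\Gamma$ be the graph of the function $t\mapsto\min\{h,(2h-\dist(t,E))^+\}$. By \eqref{flux} and \eqref{weyl}, $f_+$ is analytic in $\mathbb C^+$ and $|f_+|<1$ there. The rational function $f_-$ satisfies $|f_-|<1$ on and below $\Gamma$. For $\Im z\le0$ this follows from \eqref{flux}, and the remaining points are within $3h$ of $E$.

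The point $x$ lies below $\Gamma$. We apply Cauchy's formula to $f_-$ below $\Gamma$ and Cauchy's theorem to $f_+(z)(z-x)^{-2}$ above $\Gamma$, using boundary values of $f_+$ on $\Gamma\cap\mathbb R$. The result is
\[
|f_-'(x)|\le\frac1{2\pi}\int_\Gamma\frac{|f_+(z)-f_-(z)|}{|z-x|^2}\,|dz|.
\]
Let $O_h=\{t\in\mathbb R:\dist(t,E)>h\}$ and $\psi=m/(m+i)$. Over $O_h$ we bound the numerator by $2$. On the rest of $\Gamma$ we have $z=t+ih$ and $m(z)\in\mathcal K$, so \eqref{lip} bounds it by $C|\psi(t+ih)-\psi(x+ih)|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cauchy}
h|f_-'(x)|\le C\bigl(\alpha_h(x)+\omega_h(x)\bigr),
\end{equation}
where
\[
\alpha_h(x)^2=\int_{\mathbb R}|\psi(x+s+ih)-\psi(x+ih)|^2\frac{h\,ds}{s^2+h^2},\qquad \omega_h(x)=\frac{h}{\dist(x,O_h)}.
\]

Next we identify the left-hand side. Since $Y(N,z;x)=I+(z-x)\Omega G(N)+O((z-x)^2)$,
\[
|f_-'(x)|=\frac{|(\zeta,1)\,G(N)\,(\zeta,1)^t|}{2\Im\zeta}=\|(U_j^tG(N)U_j)^\circ\|,\qquad
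U_j=\frac1{\sqrt{\Im\zeta}}\left[\begin{array}{cc}\Im\zeta&\Re\zeta\\0&1\end{array}\right].
\]
Here we used that $|(i,1)M(i,1)^t|=2\|M^\circ\|$ for real symmetric $M$. Neither $U_j$ nor the right-hand side of \eqref{cauchy} depends on $N$. It remains to show that $\sum_j(\alpha_{h_j}^2+\omega_{h_j}^2)$ is integrable over $E$.

The function $\psi$ is bounded and is $O(1/z)$ at infinity. Thus $\psi\in H^2(\mathbb C^+)$, that is, $\psi(z)=\int_0^\infty\hat\psi(\lambda)e^{i\lambda z}d\lambda$ with $\hat\psi\in L^2$. Plancherel's theorem gives
\[
\sum_j\int_{\mathbb R}\alpha_{h_j}^2dx=4\pi^2\int_0^\infty|\hat\psi(\lambda)|^2\sum_je^{-2h_j\lambda}(1-e^{-h_j\lambda})\,d\lambda\le C\|\hat\psi\|_2^2.
\]
Let $n(h)$ be the number of bounded components of $\mathbb R\setminus E$ longer than $2h$. The set $O_h$ has $2+2n(h)$ boundary points, each at distance $h$ from $E$. Therefore $\int_E\omega_h^2dx\le4h(1+n(h))$. A component of length $l$ contributes at most $l$ to $\sum_jh_jn(h_j)$, so this sum is finite.
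\end{proof}

\section{Sufficiency and the criterion.}

Let $s_0$ be a power of $2$. We call a family of positive definite matrices $M(s)$, $s\ge s_0$, \emph{steady} if $\tau(M(s))=O(s)$ and the numbers
\[
\epsilon_j=\sup\{d(M(s),M(s')):\ s,s'\in[2^j,2^{j+1}]\}
\]
are square summable. We first show that steadiness of $G$ implies absolute continuity, and then deduce steadiness from the convergence of our series.

\begin{lemma}\label{chain}
If $M$ is steady, then there are $U_j\in SL_2(\mathbb R)$ and $\delta\in\ell^2$, $\delta_j\ge2^{-j/2}$, such that for all large $j$ and all $s\ge s_0$
\[
\tr(U_j^tM(s)U_j)\le C2^j(r^{1/2}+r^{3/2}),\qquad \|(U_j^tM(s)U_j)^\circ\|\le C\delta_j2^j(r^{1/2}+r^{3/2}),
\]
where $r=2^{-j}s$.
\end{lemma}
\begin{proof}
Choose $U_j$ so that $U_j^tM(2^j)U_j$ is scalar, and let $\delta_j=2^{-j/2}+\sum_i2^{-|i-j|/4}\epsilon_i$. If $2^k\le s\le2^{k+1}$, then $\sigma=d(M(s),M(2^j))$ is at most the sum of $\epsilon_i$ over $i$ between $j$ and $k$ inclusive. Hence $\sigma\le C(1+|j-k|)^{1/2}$ and $\sigma\le2^{|j-k|/4}\delta_j$. It follows that $\cosh\sigma\le C2^{|j-k|/4}$ and $\sinh\sigma\le\sigma\cosh\sigma\le C2^{|j-k|/2}\delta_j$. Now apply \eqref{hyp}.
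\end{proof}

\begin{lemma}\label{steady}
Almost every $x$ for which $G(s;x)$, $s\ge2$, is steady belongs to $\Sigma_{ac}(J)$.
\end{lemma}
\begin{proof}
Take $U_j,\delta_j$ from Lemma \ref{chain}. For large $j$, put $\tilde H=U_j^tHU_j$, $\tilde G=U_j^tGU_j$, and $\phi=\frac12\tr\tilde G$. For $s\ge2$ we have $\phi(s)\ge\tau(G(s))\ge cs$. For $s\le2$ we have $\|\tilde G^\circ(s)\|\le\phi(2)\le C2^{j/2}$. So, for all $s\ge0$,
\begin{equation}\label{g0}
\|\tilde G^\circ(s)\|\le C\delta_j2^j(1+2^{-j}\phi(s))^{3/2}.
\end{equation}

Let $z=x+t$, where $y=\Im t\ge2^{-j-2}$ and $|t|\le2^{-j+2}$. Put $\mu=U_j^{-1}\cdot m(z)$. Let $f(s)$ be the multiple of $U_j^{-1}Y(s)(m(z),1)^t$ for which $f(0)=(\mu,1)^t$. Then $f'=t\Omega\tilde Hf$. Lemma \ref{can} and \eqref{weyl} give $\int_0^\infty f^*\tilde Hf\,ds=\Im\mu/y$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{f0}
|f(s)|\le|f(0)|+|t|\bigl(2\phi(s)\Im\mu/y\bigr)^{1/2}\le C(1+|\mu|)(1+y\phi(s))^{1/2}.
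\end{equation}

Let $\ell=(1,-i)$, so that $\ell\Omega=-i\ell$, and put $k=e^{it\phi}f$. Since $\tilde H=\phi'I+\tilde H^\circ$, we have $(\ell k)'=-it\,\ell\tilde H^\circ k$ and $|k'|\le3|t|\phi'e^{-y\phi}|f|$. We integrate over the half-line and then by parts. There are no contributions from infinity, by \eqref{g0} and \eqref{f0}. Thus
\[
\mu-i=it\int_0^\infty\ell\tilde H^\circ k\,ds=-it\int_0^\infty\ell\tilde G^\circ k'\,ds,
\]
and
\[
|\mu-i|\le C\delta_j(1+|\mu|)\int_0^\infty(1+y\phi)^2e^{-y\phi}\,y\,d\phi\le C\delta_j(1+|\mu|).
\]
Hence $|\mu(z)-i|\le C\delta_j$ throughout this region when $j$ is large. Cauchy's estimate now gives
\[
\frac{|m'(z)|}{\Im m(z)}=\frac{|\mu'(z)|}{\Im\mu(z)}\le C\delta_j2^j\quad\text{for}\quad |\Re z-x|<2\Im z,\quad 2^{-j-1}\le\Im z\le2^{-j}.
\]
Since $\delta\in\ell^2$, the integral \eqref{areaint} is finite, and Lemma \ref{area} of the Appendix applies.
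\end{proof}

The series in \eqref{answer} compares solutions with each other, whereas steadiness also requires a bound on their size. The next two lemmas show that this bound is automatic almost everywhere.

\begin{lemma}\label{three}
Let $A_1,A_2,A_3$ be consecutive intervals, each with at least two points. For real $x$ and $y>0$,
\[
S(A_1,A_3;x+iy)\ge4y\,\tau_{A_1}\tau_{A_2}\tau_{A_3},
\]
where the right-hand side is evaluated at $x$.
\end{lemma}
\begin{proof}
Fix $n\in A_1$. Let $u_k=D_{n,k}(x+iy)$ and $b=\max A_2$. Since $F_n(u)=0$, formulas \eqref{flux} and \eqref{mono} give
\[
F_b(u)\ge y\sum_{k\in A_2}D_{n,k}(x)^2>0.
\]
Let $w(z)$ be the solution of \eqref{eq} that agrees with $u$ at $b$ and $b+1$. If $\Im z\ge0$ and $k\ge b$, then $F_k(w(z))\ge F_b(u)>0$. So the polynomial $w_k(z)$ has no zeros in the closed upper half-plane, and $|u_k|=|w_k(x+iy)|\ge|w_k(x)|$.

Write $w_k(x)=\xi_k(x)^t(\gamma'+i\gamma'')$ with $\gamma',\gamma''\in\mathbb R^2$. By \eqref{flux}, $|\det(\gamma',\gamma'')|=F_b(u)$. Therefore
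\[
\sum_{k\in A_3}|u_k|^2\ge|G_{A_3}^{1/2}\gamma'|^2+|G_{A_3}^{1/2}\gamma''|^2\ge2\tau_{A_3}F_b(u).
\]
Summation over $n$ gives $S(A_1,A_3;x+iy)\ge2y\tau_{A_3}S(A_1,A_2;x)$. It remains to use \eqref{det}.
\end{proof}

Write $I_k=W_{\theta^k}$ and $\tau_k=\tau_{I_k}$ for $k\ge j_0$. These intervals are consecutive.

\begin{lemma}\label{size}
For almost every $x$ with $\sup_kd(I_k,I_{k+1};x)<\infty$, we have $\tau_j(x)=O(\theta^j)$.
\end{lemma}
\begin{proof}
Let $E$ be a compact set of positive measure on which the supremum is bounded. It suffices to prove the claim on the sets $E_\Lambda$ of Lemma \ref{maxp}. For $k>j_0$, put $S_k(z)=S(I_{k-1},I_{k+1};z)$. The function $\ln S_k$ is subharmonic. By \eqref{mono}, Lemma \ref{alg}, and the boundedness of the coefficients,
\begin{equation}\label{sk}
S_k(z)\ge c\theta^{2k},\qquad \ln S_k(z)\le C\theta^k\ln(2+|z|),\qquad z\in\mathbb C.
\end{equation}
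For $t\in E$ and $y>0$, formulas \eqref{det}, \eqref{mono}, and Lemma \ref{three} give
\begin{equation}\label{onE}
S_k(t)\le C\tau_{k-1}(t)\tau_{k+1}(t),\qquad S_k(t+iy)\ge S_k(t)\max\{1,cy\tau_k(t)\}.
\end{equation}

Fix $j\ge j_0$ and define
\[
\Phi=\sum_{k>j_0}w_k\ln S_k,\qquad w_k=\theta^{-2|k-j|}.
\]
By \eqref{sk}, the series converges locally uniformly, and $\Phi(z)\le N\ln(2+|z|)$ with $N=C\theta^j$. Lemma \ref{maxp} provides a point $t\in E$ such that
\[
\sup_{E_\Lambda}\Phi\le\Phi(t),\qquad \Phi(t+i/N)\le\Phi(t)+\pi\Lambda.
\]
The second inequality and \eqref{onE} imply $\sum_kw_k\ln^+(\tau_k(t)/N)\le C$. Neighboring weights are comparable, and $\tau_{j_0}$ is bounded on $E$. So the first bound in \eqref{onE} gives, for $x\in E_\Lambda$,
\[
\sum_kw_k\ln\frac{S_k(x)}{N^2}\le\sum_kw_k\ln\frac{S_k(t)}{N^2}\le C.
\]
By \eqref{sk}, the terms on the left with $k\ne j+1$ add up to at least $-C$. Hence $2\tau_j(x)\tau_{j+2}(x)\le S_{j+1}(x)\le C\theta^{2j}$. Since $\tau_{j+2}\ge c\theta^j$, the lemma follows.
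\end{proof}

We can now establish \eqref{answer}.

\begin{theorem}\label{main}
Let $J$ be any matrix \eqref{jacobi} and let $\theta>1$. For almost every real $x$,
\[
\rho'(x)>0\quad\Longleftrightarrow\quad\sum_{j\ge j_0}\Delta_j(x)^2<\infty.
\]
\end{theorem}
\begin{proof}
Let $i(j)$ be the least integer with $2^{i(j)}\ge\theta^{j+1}$. By \eqref{uniform}, $\Delta_j(x)\le C\eta_{i(j)}$ for almost every $x\in\Sigma_{ac}(J)$. Each value of $i(j)$ occurs a bounded number of times, so the series converges.

Conversely, suppose that the series converges at $x$. Since $d(I_k,I_{k+1};x)\le\Delta_k(x)$, Lemma \ref{size} allows us to assume that $\tau_k=O(\theta^k)$. Put $M(s)=G_{W_s}$ for $s\ge s_0\ge\theta^{j_0}$. If $\theta^k\le s\le\theta^{k+1}$, then $W_s\subset I_k\cup I_{k+1}$, and \eqref{super} gives $\tau(M(s))=O(s)$. Each dyadic interval meets a bounded number of the intervals $[\theta^k,\theta^{k+1}]$, and vice versa. Hence $M$ is steady.

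Take $U_j,\delta_j$ from Lemma \ref{chain}, and let $N\in[2^j,2^{j+1}]$ be an integer. We have
\[
G(N)=\sum_{l\ge0:\ N\theta^{-l}\ge s_0}M(N\theta^{-l})+R,\qquad 0\le R\le G(s_0)\le CM(s_0).
\]
Lemma \ref{chain} gives $\tr(U_j^tRU_j)\le C2^{j/2}$, and its bounds for the other terms form geometric series. Thus
\[
\tr(U_j^tG(N)U_j)\le C2^j,\qquad \|(U_j^tG(N)U_j)^\circ\|\le C\delta_j2^j.
\]
By interpolation, the same holds for all real $s\in[2^j,2^{j+1}]$. Since $\tau(G(s))\ge cs$, formula \eqref{hyp} shows that $G$ is steady. Lemma \ref{steady} completes the proof.
\end{proof}

{\bf Remark.} The theorem concerns almost every energy, so it gives no information on embedded singular spectrum. Also, for a particular class of potentials the series still has to be estimated. Thus we do not obtain a shorter proof of the theorem in \cite{d}.

\section{Sine kernel and consequences of locality.}

Bulk universality holds almost everywhere on $\Sigma_{ac}(J)$ by \cite{els}; see \cite{elw} for conditions at a single point. It does not characterize this set, since Breuer \cite{br} constructed purely singular measures with sine kernel asymptotics. The rate of convergence does characterize it. Given numbers $\kappa_N>0$, put
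\[
e_N(x)=\max_{a,b\in\mathbb C,\ |a|,|b|\le1}\left|\frac{K_N(x+a/\kappa_N,\,x+b/\kappa_N)}{K_N(x,x)}-\frac{\sin(a-b)}{a-b}\right|.
\]

\begin{theorem}\label{sine}
For almost every real $x$, we have $\rho'(x)>0$ if and only if there are positive $\kappa_N=O(N)$, depending on $x$, such that
\begin{equation}\label{rate}
\sum_j\ \max_{2^j\le N\le2^{j+1}}e_N(x)^2<\infty.
\end{equation}
\end{theorem}
\begin{proof}
Let $x$ satisfy the conclusions of Lemma \ref{linear} and Theorem \ref{nec}. For $N\ge2$ take $\kappa_N=\tau(G(N))$, which is comparable to $N$. Let $2^j\le N\le2^{j+1}$, $U=U_{j+1}$, and $\eta=\eta_{j+1}$. Define $\tilde H,\tilde G,\phi$ with this $U$ as in Lemma \ref{steady}, and put $\tilde Y=U^{-1}YU$. By \eqref{hyp}, $\phi(N)=\kappa_N(1+O(\eta))$.

For $z=x+t$, $t=a/\kappa_N$, $|a|\le2$, we have
\[
(e^{-t\phi\Omega}\tilde Y)'=te^{-t\phi\Omega}\,\Omega\tilde H^\circ\,\tilde Y.
\]
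The factors $e^{-t\phi\Omega}$ and $\tilde Y$ have uniformly bounded variation on $[0,N]$. Integration by parts and \eqref{frame} give $\tilde Y(N,z)=e^{a\Omega}+O(\eta)$.

Let $\gamma=U^{-1}(1,0)^t$. Differentiating in $s$ and using Lemma \ref{can}, we find
\[
(w-z)K_N(z,w)=\det\bigl(\tilde Y(N,z)\gamma,\ \tilde Y(N,w)\gamma\bigr).
\]
Therefore
\[
K_N(x+a/\kappa_N,x+b/\kappa_N)=\kappa_N|\gamma|^2\Bigl(\frac{\sin(a-b)}{a-b}+O(\eta)\Bigr)
\]
for $|a|\le1$, $|b|=2$. By the maximum principle this also holds for $|b|\le2$. Hence $e_N=O(\eta_{j+1})$, and \eqref{rate} follows.

Now assume \eqref{rate}. We may suppose that $x$ is not an eigenvalue of $J$. By Lemma \ref{steady}, it suffices to prove that $G$ is steady. Let $P,Q,\dot P,\ddot P$ be the step functions equal to $P_n(x),Q_n(x),P_n'(x),P_n''(x)$ on $(n-1,n]$. From now on a prime denotes $d/ds$. Put $\alpha=G_{11}$, $\beta=G_{12}$, $\tau=\tau(G)$, and
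\[
L=\int_0^sP\dot P,\qquad R=\int_0^sQ\dot P,\qquad X=\int_0^s\dot P^2,\qquad Z=\int_0^sP\ddot P,\qquad V=\frac{L^2}\alpha-Z.
\]
Then $\alpha\to\infty$. Expanding $P_n(z)=\xi_n(x)^tY(s)(1,0)^t$ in powers of $z-x$, we obtain
\[
\dot P=\alpha Q-\beta P,\qquad \ddot P=2(LQ-RP).
\]
Direct differentiation gives first $\alpha R-\beta L=X-Z/2$, and then
\begin{equation}\label{ode}
V'=\frac{\alpha'}\alpha\Bigl(2X-Z-\frac{L^2}\alpha\Bigr),\qquad
\Bigl(\frac{\tau^2}\alpha\Bigr)'=\frac{X'}{\alpha^2},\qquad
\Bigl(\frac\beta\alpha\Bigr)'=\frac{L'}{\alpha^2}.
\end{equation}

Let $\epsilon_j=\max_{2^j\le N\le2^{j+1}}e_N$, and put $\epsilon(s)=\epsilon_j$ on $[2^j,2^{j+1})$. At $s=N$, the quantities $L,X,Z$ are derivatives of $K_N$ at $(x,x)$. Cauchy's estimates give
\[
L=O(e_N)\kappa_N\alpha,\qquad X=(\tfrac13+O(e_N))\kappa_N^2\alpha,\qquad Z=(-\tfrac13+O(e_N))\kappa_N^2\alpha.
\]
The functions $\alpha,L,X,Z$ are linear between integers, and the geometric mean is concave. So for all large real $s$,
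\[
|L|\le C\epsilon\sqrt{\alpha X},\qquad |X+Z|\le C\epsilon X,\qquad 0<X\le Cs^2\alpha.
\]
Thus $V=(1+O(\epsilon))X$ and, by \eqref{ode}, $V'/V=(3+O(\epsilon))\alpha'/\alpha$. Put $w=(3V/\alpha^3)^{1/2}$. For $s\ge s_1$, with $s_1$ large,
\begin{equation}\label{slow}
|w'/w|\le C\epsilon\,\alpha'/\alpha\le\tfrac14\alpha'/\alpha.
\end{equation}
In particular, $\sigma=w^2\alpha$ increases to infinity and $\sigma'=(1+O(\epsilon))w^2\alpha'$. Integrating the second formula in \eqref{ode} by parts, we get
\begin{equation}\label{tau}
\frac{\tau^2}\alpha=O(1)+\frac X{\alpha^2}+2\int_{s_1}^s\frac{X\alpha'}{\alpha^3}=\sigma+O\Bigl(1+\epsilon\sigma+\int_{s_1}^s\epsilon\,d\sigma\Bigr).
\end{equation}
Hence $\tau/(w\alpha)\to1$. Since $\tau\ge cs$ and $w\alpha=(3V/\alpha)^{1/2}\le Cs$, both $\tau$ and $w\alpha$ are comparable to $s$.

By \eqref{slow}, the logarithmic derivative of $w\alpha$ lies between $\frac34\alpha'/\alpha$ and $\frac54\alpha'/\alpha$. Therefore $\ln\alpha$ has bounded increments on dyadic intervals, and $\sigma(r)/\sigma(s)\le C(r/s)^{2/5}$ for $s_1\le r\le s$. Returning to \eqref{tau}, we find that on $[2^j,2^{j+1}]$
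\[
\tau/\alpha=w\,(1+O(\delta_j)),\qquad \delta_j=2^{-2j/5}+\sum_{k\le j}2^{-2(j-k)/5}\epsilon_k.
\]
On the same interval, $\ln w$ changes by $O(\epsilon_j)$. Since $|L|\le C\epsilon w\alpha^2$, the third formula in \eqref{ode} and an integration by parts show that $\beta/\alpha$ changes by $O(\epsilon_jw)$. So the point $(-\beta+i\tau)/\alpha$ stays in a set of hyperbolic diameter $O(\delta_j)$. As $\delta\in\ell^2$, the family $G$ is steady.
\end{proof}

We turn to two consequences of locality. All matrices below are of the form \eqref{jacobi}. The first says that a.c. spectrum survives when long pieces of operators are moved, reversed, and joined along overlaps.

\begin{corollary}\label{paste}
Let $J,J^{(1)},\ldots,J^{(r)}$ be Jacobi matrices and let $\lambda,C_0>1$. Suppose that, for every large $N$, the block of $J$ with indices in $[N,\lambda N]$ occurs, possibly in reversed order, in one of the $J^{(i)}$ at indices not exceeding $C_0N$. Then
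\[
\Sigma_{ac}(J)\supset\bigcap_{i=1}^r\Sigma_{ac}(J^{(i)}).
\]
\end{corollary}
\begin{proof}
Take $\theta=\sqrt\lambda$. The number $d(A,B;x)$ is determined by any block containing $A\cup B$. It does not change when that block is translated or reversed together with $A$ and $B$. So, for large $j$, $\Delta_j(x)$ equals some $d(A,B;x)$ for one of the $J^{(i)}$, with $A,B\subset[1,C\theta^j]$ and $|A|,|B|\ge c\theta^j$. Apply \eqref{uniform} to each $J^{(i)}$, and then Theorem \ref{main} to $J$.
\end{proof}

The second says that obstructions which are not square summable cannot be compensated elsewhere.

\begin{corollary}\label{pearson}
Let $\epsilon\in(0,1)$ and let $N_k$ be positive integers with $N_{k+1}\ge(1+\epsilon)N_k$. Suppose that, for each $k$, the blocks of $J$ and $\tilde J$ with indices $|n-N_k|<\epsilon N_k$ differ only in that $\tilde v_{N_k}=v_{N_k}+\lambda_k$. If $\sum\lambda_k^2=\infty$, then $\Sigma_{ac}(J)\cap\Sigma_{ac}(\tilde J)$ has measure zero.
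\end{corollary}
\begin{proof}
For large $k$, let $A$ and $B$ be the parts of the $k$-th window to the left and to the right of $N_k$. A solution for $\tilde J$ that equals $\xi_n^t\gamma$ on $A$ equals $\xi_n^tM\gamma$ on $B$, where $M=I-\lambda_k\Omega\xi_{N_k}\xi_{N_k}^t$. Writing $\tilde d$ for the quantity $d$ of $\tilde J$, we get
\[
d(G_B,M^tG_BM)\le d(A,B;x)+\tilde d(A,B;x).
\]
By \eqref{uniform}, the right-hand side is square summable in $k$ for almost every $x$ in the intersection.

Choose $U\in SL_2(\mathbb R)$ with $U^tG_BU$ scalar. By Lemma \ref{linear} and \eqref{super}, $U$ is bounded uniformly in $k$. By \eqref{hyp},
\[
\cosh d(G_B,M^tG_BM)=1+\tfrac12\lambda_k^2|U^t\xi_{N_k}|^4.
\]
Thus $\sum_k\lambda_k^2|\xi_{N_k}(x)|^4<\infty$ almost everywhere on the intersection.

Suppose that the intersection has positive measure. Choose a subset $E$ of positive measure on which this sum is bounded, and on which the densities of the orthogonality measures of $P_n$ and $a_1Q_{n+1}$ are bounded below. Then $\int_E|\xi_n|^2dx\le C$ for all $n$. Since $|\xi_n||\xi_{n+1}|\ge1/a_n\ge c$, the Cauchy--Schwarz inequality gives $\int_E|\xi_n|^2dx\ge c$, and then $\int_E|\xi_n|^4dx\ge c$. Integrating the sum over $E$, we obtain $\sum\lambda_k^2<\infty$, a contradiction.
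\end{proof}

{\bf Remark.} Let $J$ satisfy the hypotheses of Last's conjecture, so that $\Sigma_{ac}(J)=[-2,2]$ by \cite{d}. The free operator is then a right limit of $\tilde J$. By \cite{ls}, $\Sigma_{ac}(\tilde J)$ is contained in the essential support of the a.c. spectrum of every right limit. So $\tilde J$ has no a.c. spectrum at all, whatever its coefficients are outside the windows. For very sparse perturbations of the free operator this goes back to \cite{p,kls}, and perturbations that do not tend to zero are treated on general backgrounds in \cite{rem}.

\section{Appendix}

The first lemma rests on the constrained energy problem of Rakhmanov \cite{ra}; see also \cite{ds}.

\begin{lemma}\label{maxp}
Let $E\subset\mathbb R$ be compact, $|E|>0$, and $\Lambda>1/|E|$. There is a continuous function $g\ge0$ on $\mathbb C$, harmonic off $E$, with the following properties.
\begin{enumerate}
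\item The set $E_\Lambda=\{t\in E:g(t)=0\}$ satisfies $|E\setminus E_\Lambda|\le1/\Lambda$.
\item $g(t+iy)\le g(t)+\pi\Lambda y$ for real $t$ and $y>0$.
\item If $N>0$, $\Phi$ is subharmonic in $\mathbb C$, and $\Phi(z)\le N\ln(2+|z|)+O(1)$, then $\Phi-Ng$ attains its maximum over $\mathbb C$ at some $t\in E$. In particular, $\sup_{E_\Lambda}\Phi\le\Phi(t)$ and $\Phi(t+i/N)\le\Phi(t)+\pi\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Maximize $\iint\ln|s-t|f(s)f(t)\,ds\,dt$ over functions on $E$ with $0\le f\le\Lambda$ and $\int f=1$. This class is weakly compact in $L^2(E)$ and the kernel is Hilbert--Schmidt, so a maximizer $f$ exists. Its potential $u(z)=\int\ln|z-t|f(t)\,dt$ is continuous.

Let $u_0$ be the essential infimum of $u$ on $\{f>0\}$. Then $u\le u_0$ almost everywhere on $\{t\in E:f(t)<\Lambda\}$, since otherwise a small transfer of mass would increase the integral. By continuity, $u\ge u_0$ on the support of $f\,dt$. By the minimum principle, $u\ge u_0$ everywhere.

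Put $g=u-u_0$. Property (1) holds because $|\{f=\Lambda\}|\le1/\Lambda$. Property (2) holds because $\partial_yg$ is $\pi$ times the Poisson integral of $f$. Finally, $g=\ln|z|+O(1)$ at infinity. So $\Phi-Ng$ is upper semicontinuous, bounded above, and subharmonic off $E$. The point at infinity is removable, and the maximum principle gives (3).
\end{proof}

The second lemma is a hyperbolic form of the area theorem. Results of this kind are known; see Gonz\'alez and Nicolau \cite{gn}. We include a proof by the usual sawtooth argument \cite[Chapter VII]{st}.

\begin{lemma}\label{area}
Let $m:\mathbb C^+\to\mathbb C^+$ be analytic. Then $\Im m(x+i0)>0$ for almost every $x$ such that
\begin{equation}\label{areaint}
\iint_{|t-x|<2y<2}\frac{|m'(t+iy)|^2}{(\Im m(t+iy))^2}\,dt\,dy<\infty.
\end{equation}
\end{lemma}
\begin{proof}
Let $u=\ln\bigl(|m+i|^2/(4\Im m)\bigr)\ge0$. Its Laplacian $\nabla^2u$ is the integrand in \eqref{areaint}. By the Schwarz--Pick lemma, $|\nabla u|\le3|m'|/\Im m\le3/y$.

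Let $E_0$ be a bounded set on which the integral \eqref{areaint} is bounded. It suffices to consider a compact set $E\subset E_0$ such that $|E_0\cap(x-r,x+r)|\ge r$ for all $x\in E$ and $r\le r_0<1$. For $0<\epsilon<r_0$, put
\[
\Pi_\epsilon=\{t+iy:\ \dist(t,E)+\epsilon<y<r_0\}.
\]
If $t+iy\in\Pi_\epsilon$, then $|\{x\in E_0:|t-x|<2y\}|\ge y$. Integrating \eqref{areaint} over $E_0$, we get $\iint_{\Pi_\epsilon}y\nabla^2u\le C$ uniformly in $\epsilon$.

The boundary of $\Pi_\epsilon$ has bounded length. It consists of a horizontal top and a bottom that lies on a Lipschitz graph. Green's formula for $u$ and $y$ gives
\[
\int_{\rm bottom}u\,dt=\int_{\rm top}u\,dt+\iint_{\Pi_\epsilon}y\nabla^2u-\int_{\partial\Pi_\epsilon}y\,\partial_\nu u\,|dz|\le C.
\]
Hence $\int_Eu(x+i\epsilon)\,dx\le C$. By Fatou's lemma, $\liminf_{\epsilon\to0}u(x+i\epsilon)<\infty$ for almost every $x\in E$. Since $m(x+i0)$ exists and is finite almost everywhere, its imaginary part is positive almost everywhere on $E$.
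\end{proof}

\end{document}
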